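\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\odd}{\cH^{\mathrm{odd}}(4)}
\newcommand{\hyp}{\cH^{\mathrm{hyp}}(4)}
\newcommand{\G}{GL^+(2,\bR)}
\newcommand{\Tm}{Teichm\"uller}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Classification of non-arithmetic orbit closures in $\cH(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every proper $\G$ orbit closure in $\odd$ is either an arithmetic \Tm\ curve or is contained in the Prym locus. Previously this was known with finitely many undetermined exceptions.

We also show that $\hyp$ contains exactly two non-arithmetic \Tm\ curves. This completes the list of orbit closures in $\cH(4)$, apart from those of square-tiled surfaces.
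\end{abstract}

\maketitle

\section{Introduction}

A translation surface with closed $\G$ orbit is called a \emph{Veech surface}, and its orbit is called a \emph{\Tm\ curve}. The curve is \emph{arithmetic} if it contains a square-tiled surface. Arithmetic curves are dense in every stratum, and the difficulty lies in finding the others.

The stratum $\cH(4)$ has two components, $\odd$ and $\hyp$. The first contains the \emph{Prym locus}, which consists of the surfaces $(X,\omega)$ having an involution that negates $\omega$ and fixes four points. Our main result is

\begin{thm}\label{T:odd}
A proper orbit closure in $\odd$ is either an arithmetic \Tm\ curve or is contained in the Prym locus.
\end{thm}

Aulicino, Nguyen and Wright \cite{ANW} proved this for orbit closures of rank at least two. Using work of Matheus and Wright \cite{MW}, they deduced that only finitely many non-arithmetic \Tm\ curves lie outside the Prym locus. Theorem \ref{T:odd} removes the hypothesis on rank and shows that this finite set is empty. The same method applies to the other component.

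\begin{thm}\label{T:hyp}
There are exactly two non-arithmetic \Tm\ curves in $\hyp$. They are generated by the double regular heptagon and by the regular $12$-gon.
\end{thm}

The non-arithmetic curves in the Prym locus were discovered by McMullen \cite{McPrym} and enumerated by Lanneau and Nguyen \cite{LN}. So we obtain

\begin{cor}\label{C:list}
An orbit closure in $\cH(4)$ is a component of the stratum, the Prym locus, an arithmetic \Tm\ curve, one of McMullen's Prym curves, or the orbit of the double regular heptagon or of the regular $12$-gon.
\end{cor}

We do not sort the square-tiled surfaces into orbits, and we do not treat the strata of genus three with more than one zero.

We now describe earlier work. McMullen classified the non-arithmetic orbit closures in genus two \cite{McSpin,McTor,McDyn}. Those of higher rank are known in genus three \cite{NW,ANW,AN1,AN2}, in hyperelliptic components \cite{Ap}, in rank at least $g/2+1$ \cite{AW}, and, very recently, in $\cH(6)$ \cite{AA,SY}.

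Much less is known about closed orbits. Finiteness theorems appear in \cite{BM,MW,BHM,EFW}. Some are ineffective, and the bounds of \cite{BHM} are too large for a computer search. Certain Prym loci are treated in \cite{LM,BF}. For curves whose trace field has degree equal to the genus, Winsor \cite{Win} settled $\cH^{\mathrm{hyp}}(2,2)$, and Lee settled $\cH^{\mathrm{hyp}}(g-1,g-1)$ for $g\geq3$ \cite{Lee1} and $\cH^{\mathrm{hyp}}(2g-2)$ for $g\geq 5$ \cite{Lee2}. These results do not cover either component of $\cH(4)$, where we must also allow quadratic trace fields.

Our starting point is borrowed. Following Yu--Zuo \cite{YZ} and Bainbridge--Habegger--M\"oller \cite{BHM}, a second eigenform vanishes at the zero of $\omega$. As in \cite{BHM,Lee2}, this ties the positions of the nodes at a cusp to the circumferences of the cylinders. In one case we also use the cross-ratio equation of Bainbridge and M\"oller \cite{BM}.

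The new step is to expand two identities satisfied by the eigenforms to \emph{first order} at the cusp. (Plumbing expansions at cusps were used by Aulicino and Norton \cite{ANo} to study Shimura--\Tm\ curves.) Outside the Prym locus, the linear terms force the moduli of the cylinders to be proportional to $(1,1,n)$, and for $n\geq2$ they give a very simple algebraic equation. Galois conjugation and a few inequalities then finish the proof. No computer search is needed.

\section{\Tm\ curves and their eigenforms}

This section collects the known results on which the proof rests.

Let $(X,\omega)\in\cH(4)$ be a Veech surface, with zero $P$. The direction of any saddle connection is periodic, and its cylinders have commensurable moduli. Stretching these cylinders leads to a cusp, and all cusps arise in this way \cite{V}. The trace field $K$ has degree at most three, and $K=\bQ$ exactly in the arithmetic case \cite{GJ}. \emph{From now on we assume $K\neq\bQ$.}

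A suitable finite cover $S$ of the projectivized orbit carries a family of curves which extends to a family of stable curves over the compactification $\overline S$, with a multitwist as the monodromy at each cusp. Since $\omega$ has one zero, the saddle connections in a periodic direction form a connected graph. Hence the core curves of the cylinders are independent in homology, and there are at most three of them. Moreover the stable curve at the cusp is irreducible, and the limit of $\omega$ has simple poles at the nodes and vanishes only at $P$.

\begin{thm}[M\"oller \cite{Mo}]\label{T:Mo}
The field $K$ is totally real. The plane $\bV_0\subset H^1(X,\bR)$ spanned by the real and imaginary parts of $\omega$ is defined over $K$ and has $[K:\bQ]$ Galois conjugates. Together with a complement defined over $\bQ$, they split $H^1(X,\bR)$ as a symplectically orthogonal direct sum of variations of Hodge structure over $S$.
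\end{thm}

In our situation there are therefore three planes $\bV_0,\bV_1,\bV_2$. The Hodge bundle on $\overline S$ splits accordingly into line bundles, $E=L_0\oplus L_1\oplus L_2$. Here $L_0$ is spanned by $\omega$ and has positive degree.

\begin{thm}[Chen--M\"oller \cite{CM}]\label{T:CM}
The ratio $\deg E/\deg L_0$ is $8/5$ for \Tm\ curves in $\odd$, and $9/5$ for those in $\hyp$.
\end{thm}

The next lemma is a special case of the argument in \cite{YZ,BHM}. We include the proof because $K$ may be quadratic.

\begin{lem}\label{L:HN}
After possibly exchanging $\bV_1$ and $\bV_2$, all forms in $L_1$ vanish at $P$. Both $L_1$ and $L_2$ have positive degree.
\end{lem}

\begin{proof}
Let $\psi$ be the cotangent line at $P$, and let $\ell$ be its degree. On every fiber $\omega$ has divisor $4P$, so $L_0\cong\psi^5$ and $\ell>0$. Every fiber is irreducible, so by Riemann--Roch it has a stable form not vanishing at $P$. Thus evaluation at $P$ is a surjection $L_1\oplus L_2\to\psi$.

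If it were nonzero on both summands, we would have $\deg E\leq7\ell$, contrary to Theorem \ref{T:CM}. So it vanishes on $L_1$, say. Then $\deg L_2=\ell$, and $\deg L_1$ is $2\ell$ or $3\ell$.
\end{proof}

\section{Finding three cylinders}

In this section we choose a cusp and attach three orthogonal vectors to it.

Consider a periodic direction with core curves $\alpha_i$. Scale the moduli to be coprime positive integers $\mu_i$. The logarithm of the monodromy at the cusp is a multiple of the rational nilpotent operator
$$N\xi=\sum_i\mu_i\,\xi(\alpha_i)\,\alpha_i^*,$$
where $\alpha_i^*$ is the Poincar\'e dual of $\alpha_i$. This operator preserves the three planes, and its rank is the number of cylinders.

\begin{lem}
Some periodic direction has three cylinders.
\end{lem}

\begin{proof}
The operator $N$ is nonzero on $\bV_0$, and hence on its conjugates. If $K$ is cubic we are done. Otherwise the remaining plane is rational and defines a family of elliptic curves over $S$. If $N$ vanished on this plane at every cusp, the $j$-invariant would have no poles on $\overline S$ and so would be constant. The corresponding line bundle would then have degree zero, contradicting Lemma \ref{L:HN}.
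\end{proof}

Fix any direction with three cylinders. Then $N$ has rank one on each plane. The map $\xi\mapsto(\xi(\alpha_i))_i\in\bR^3$ has the same kernel as $N$, so it sends each plane to a line. Let
$$c,\quad b,\quad d\ \in\bR^3$$
span the images of $\bV_0$, $\bV_1$, $\bV_2$ respectively. Up to sign and a common factor, the $c_i$ are the circumferences. The lines $L_0,L_1,L_2$ are spanned by the holomorphic forms with $\alpha$-periods $c,b,d$. Since $N\bV_j\subset \bV_j$ is symplectically orthogonal to the other two planes,
\begin{equation}\label{E:orth}
\sum\mu_ic_ib_i=\sum\mu_ic_id_i=\sum\mu_ib_id_i=0.
\end{equation}

Automorphisms of $\bC$ permute these three lines as they permute the planes. So, up to scaling the vectors, we are in one of three cases.
\begin{itemize}
\item[(C)] $K$ is cubic, and some automorphism sends $(c,d,b)$ to $(d,b,c)$.
\item[(Q1)] $b$ is rational, and some automorphism exchanges $c$ and $d$.
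\item[(Q2)] $d$ is rational, and some automorphism exchanges $c$ and $b$.
\end{itemize}
A polynomial relation with rational coefficients, homogeneous in each vector, remains true after the indicated permutation. We call the new relation a \emph{conjugate} of the old one. In case (C) the entries of each vector are independent over $\bQ$, since a rational relation would hold on a basis of $\bR^3$.

Throughout, $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$.

\section{Equations at the cusp}

This section derives the first order equations.

Replace each cylinder by two half-infinite cylinders. The result is a sphere, with a coordinate $z$ in which $P=\infty$. The ends of the $i$-th cylinder are points $z_i^\pm=m_i\pm\delta_i$, and these six points are distinct. Put $Q_i=(z-z_i^+)(z-z_i^-)$, and for $e\in\bC^3$ let
$$\eta_e=\sum_i\frac{2e_i\delta_i\,dz}{Q_i}$$
be the form with residue $\pm e_i$ at $z_i^\pm$. After scaling, the limit of $\omega$ is $\eta_c$, which is a constant multiple of $dz/Q_1Q_2Q_3$. Reversing the orientation of $\alpha_i$ changes the signs of $c_i,b_i,d_i$ and $\delta_i$.

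Identify the half-infinite cylinders at $z_i^+$ and $z_i^-$ with punctured unit discs, by coordinates $s_i$ and $s_i'$ in which $\eta_c=c_i\,ds_i/s_i$ and $\eta_c=-c_i\,ds_i'/s_i'$. For small $t=(t_1,t_2,t_3)$, the gluing $s_is_i'=t_i$ produces a curve $X_t$. Each $\eta_e$ extends to a form $\eta_e(t)$ on $X_t$ with the same $\alpha$-periods, holomorphically in $t$ \cite[Chapter III]{Fay}. When all $t_i\neq0$, the pair $(X_t,\eta_c(t))$ lies in $\cH(4)$, and its $i$-th cylinder is $|t_i|<|s_i|<1$. Shearing and stretching our Veech surface traces out a curve
\begin{equation}\label{E:curve}
t_i=\kappa_i\tau^{\mu_i},\qquad |\kappa_i|=1,\quad 0<|\tau|\ll1.
\end{equation}

Let $f=\eta_b/\eta_c$ and $g=\eta_d/\eta_c$. Define two holomorphic functions of $t$. The first, $A(t)$, is the coefficient of $dz/z^2$ in the expansion of $\eta_b(t)$ at $P$. The second is
$$B(t)=\sum_i\mu_ic_i^2\cdot\big(\text{constant term of the Laurent series of $fg$ in }s_i\big).$$
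Write $A_i$ and $B_i$ for their partial derivatives at $t=0$.

\begin{prop}\label{P:AB}
Both $A$ and $B$ vanish along \eqref{E:curve}. There are constants $\lambda_i\neq0$ such that
\begin{align*}
A_i&=\lambda_i\,c_i\,\big(f'(z_i^-)-f'(z_i^+)\big),\\
B_i&=\lambda_i\,\mu_ic_i^2\,\big(f'(z_i^+)g'(z_i^-)+f'(z_i^-)g'(z_i^+)\big),
\end{align*}
where $f$ and $g$ are taken at $t=0$ and differentiated in $z$.
\end{prop}

\begin{proof}
Lemma \ref{L:HN} gives the vanishing of $A$. Along the \Tm\ curve, the derivative of the cohomology class of $\eta_b$ lies in $\bV_1\otimes\bC$, so its cup product with $\eta_d$ is zero. By the Ahlfors--Rauch formula (see \cite[Section 2]{FMZ}), this cup product is a nonzero multiple of the integral of $fg$ against flat area. The mean of $fg$ over a cylinder is its constant Laurent coefficient, and the areas are proportional to $\mu_ic_i^2$. So $B$ vanishes.

On the $i$-th cylinder write
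$$f=\frac{b_i}{c_i}+\sum_{l\geq1}\big(a_ls_i^l+a_l's_i'^{\,l}\big),$$
and expand $g$ likewise, with coefficients $\tilde a_l,\tilde a_l'$. The coefficients are holomorphic in $t$. At $t=0$ we have $a_1=\lambda^+f'(z_i^+)$ and $a_1'=\lambda^-f'(z_i^-)$, where $\lambda^+=(dz/ds_i)(0)$ and $\lambda^-=(dz/ds_i')(0)$. Set $\lambda_i=\lambda^+\lambda^-$. The constant term of $fg$ is
$$b_id_i/c_i^2+t_i(a_1\tilde a_1'+a_1'\tilde a_1)+O(t_i^2),$$
which gives $B_i$.

The same expansion shows that $\partial\eta_b/\partial t_i$ at $t=0$ is a form on the sphere whose only polar parts are $c_ia_1'\,ds_i/s_i^2$ and $-c_ia_1\,ds_i'/s_i'^{\,2}$. It is therefore
$$\lambda_ic_i\left(\frac{f'(z_i^-)}{(z-z_i^+)^2}-\frac{f'(z_i^+)}{(z-z_i^-)^2}\right)dz,$$
which gives $A_i$.
\end{proof}

Call the $i$-th cylinder \emph{isolated} if $\mu_i$ is not a combination of $\mu_j$ and $\mu_k$ with nonnegative integer coefficients.

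\begin{cor}\label{C:moduli}
If the $i$-th cylinder is isolated, then $A_i=B_i=0$. If no cylinder is isolated, then after relabeling $\mu=(1,1,n)$ for an integer $n\geq1$, and
\begin{equation}\label{E:linear}
\sum_{\mu_i=1}\kappa_iA_i=\sum_{\mu_i=1}\kappa_iB_i=0.
\end{equation}
In particular, $A_1B_2=A_2B_1$ if $n\geq2$.
\end{cor}

\begin{proof}
Substitute \eqref{E:curve} into the Taylor series of $A$ and $B$. For an isolated cylinder, the only monomial contributing to $\tau^{\mu_i}$ is $t_i$. If no cylinder is isolated, the smallest modulus occurs twice and divides the third. The coefficients of $\tau$ then give \eqref{E:linear}.
\end{proof}

\section{Setting up the cases}

In this section we locate the nodes and introduce the quantities used in the rest of the proof.

Since $\eta_c$ and $\eta_b$ vanish at $P$, we have $\sum c_i\delta_i=\sum b_i\delta_i=0$. By \eqref{E:orth} we may scale and translate $z$ so that
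$$\delta_i=\mu_id_i,\qquad m_1+m_2+m_3=0.$$
In particular $d_i\neq0$. Define the nonzero real numbers
$$\gamma_i=c_i\delta_i,\qquad \rho_i=c_i/d_i=\mu_i\gamma_i/\delta_i^2.$$
The $\rho_i$ are not all equal. The function $f$ is a nonconstant polynomial of degree at most three, and $g$ is a multiple of $\sum\mu_id_i^2Q_jQ_k$.

Expanding $\eta_c$ at its fourfold zero gives
\begin{equation}\label{E:moments}
\sum\gamma_i=\sum\gamma_im_i=\sum\gamma_i(3m_i^2+\delta_i^2)=\sum\gamma_i(m_i^3+m_i\delta_i^2)=0.
\end{equation}
The first two equations show that there is a $\beta\in\bC$ with
$$m_j-m_k=\beta\gamma_i\quad\text{for all }i.$$
If $\beta=0$, then all $m_i$ vanish. The map $z\mapsto-z$ then extends to an involution of $X_t$ with eight fixed points, namely $0$, $\infty$ and two in each cylinder. So in this case the curve lies in $\hyp$.

Now suppose that $\mu=(1,1,n)$. For two of our three vectors, put $[e,e']=(e_1e_1'-e_2e_2')/(ne_3e_3')$. By \eqref{E:orth},
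\begin{equation}\label{E:bracket}
(\mu_ie_ie_i')_i\ \text{ is proportional to }\ (x-1,\,-x-1,\,2),\qquad x=[e,e'].
\end{equation}
Set
$$p=[c,d],\qquad q=[d,b],\qquad r=[b,c],$$
where $q$ and $r$ are defined when $b_3\neq0$. Conjugation acts by $p\mapsto q\mapsto r\mapsto p$ in case (C), exchanges $q$ and $r$ in case (Q1), and exchanges $p$ and $q$ in case (Q2). Exchanging the first two cylinders negates all three numbers.

The vector $(\mu_ib_i)$ is proportional to $c\times d$. Hence, for any $\mu$, we have $b_i=0$ if and only if $\rho_j=\rho_k$. When $q$ and $r$ are defined, it also follows that
\begin{equation}\label{E:qr}
q=\frac{\rho_1+\rho_2-2\rho_3}{\rho_1-\rho_2},\qquad
r=\frac{\rho_1^{-1}+\rho_2^{-1}-2\rho_3^{-1}}{\rho_1^{-1}-\rho_2^{-1}}.
\end{equation}

\begin{lem}\label{L:pqr}
Suppose $\mu=(1,1,n)$ and $b_3\neq0$.
\begin{enumerate}
\item We have $p\neq q$.
\item If $q=r$, then after possibly exchanging the first two cylinders, $q=1$ and $p<-1$.
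\item In case (C), one of $|p|,|q|,|r|$ is less than $1$ and the other two are greater than $1$.
\end{enumerate}
\end{lem}

\begin{proof}
If $p=q$, then \eqref{E:bracket} makes $b$ proportional to $c$, which is false.

If $q=r$, then $(b_id_i)$ is proportional to $(b_ic_i)$, so some entry of $b$ vanishes, say $b_1$. Then $q=1$ and $\rho_2=\rho_3$. So $\gamma_2\gamma_3>0$, which means $p<-1$.

By \eqref{E:bracket}, $1-[e,e']^2$ has the sign of $e_1e_2\cdot e_1'e_2'$. In case (C) the numbers $c_1c_2$, $b_1b_2$, $d_1d_2$ are nonzero. They do not all have the same sign, because the normalized vectors $(\sqrt{\mu_i}e_i)_i$ are the rows of an orthogonal matrix, whose first two columns are orthogonal. So exactly two of them share a sign.
\end{proof}

When $\mu=(1,1,1)$ we also write
$$U_i=c_i^2/|c|^2,\qquad V_i=d_i^2/|d|^2,\qquad T_i=b_i^2/|b|^2.$$
The columns of the same orthogonal matrix have unit length, so
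\begin{equation}\label{E:UVT}
U_i+V_i+T_i=1.
\end{equation}

\medskip\noindent{\bf Guide to the case analysis.} Sections \ref{S:Prym} and \ref{S:imp} assume $\beta\neq0$. Proposition \ref{P:Prym} gives a criterion for the curve to lie in the Prym locus, and Lemma \ref{L:iso} verifies it when some cylinder is isolated. Lemmas \ref{L:n2} and \ref{L:n1} verify it for $n\geq2$ and $n=1$. Section \ref{S:hyp} treats $\beta=0$.

\section{The Prym locus}\label{S:Prym}

This section gives conditions under which the curve lies in the Prym locus. We assume $\beta\neq0$, so that the $m_i$ are distinct.

Let $\eps_2,\eps_3$ be the elementary symmetric functions of the $m_i$. The vectors orthogonal to $\gamma$ are spanned by $(1,1,1)$ and $m$. This span contains $(m_i^3)$, because $m_i^3=\eps_3-\eps_2m_i$, but it does not contain $(m_i^2)$. The third equation in \eqref{E:moments} gives $\delta_i^2=3a+a'm_i-3m_i^2$ for some constants $a,a'$, and the fourth then gives $a'=0$. Thus
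\begin{equation}\label{E:delta}
\delta_i^2=3(a-m_i^2).
\end{equation}
Since $(m_j-m_k)^2=-4\eps_2-3m_i^2$, it follows that
\begin{equation}\label{E:Z}
\delta_i^2-\beta^2\gamma_i^2\ \text{ is independent of }i.
\end{equation}

Put
$$F=z^3-3az,\qquad G=z^4-(6a+4\eps_2)z^2+8\eps_3z.$$
By \eqref{E:delta}, $F(z_i^+)=F(z_i^-)$, so $F\eta_c$ is a stable form vanishing at $P$. Such forms make up a two dimensional space, so $f$ is an affine function of $F$. Multiplying out gives $Q_jQ_k=G+2m_iF+\text{const}$. So $g$ is an affine function of $G+\sigma F$, where
$$\sigma=2\sum\mu_id_i^2m_i\Big/\sum\mu_id_i^2.$$
Again by \eqref{E:delta},
$$F'(z_i^\pm)=2\delta_i(\delta_i\pm3m_i),\qquad G'(z_i^\pm)=8\delta_i(m_i\delta_i\mp\eps_2).$$
Proposition \ref{P:AB} now gives, up to nonzero factors independent of $i$,
\begin{equation}\label{E:ABodd}
\begin{gathered}
A_i=\lambda_i\gamma_im_i,\qquad B_i=\lambda_i\mu_i\gamma_i^2H_i,\\
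H_i=4m_i(\delta_i^2+3\eps_2)+\sigma(\delta_i^2-9m_i^2).
\end{gathered}
\end{equation}

\begin{prop}\label{P:Prym}
If $m_3=0$ and $\mu_1=\mu_2$, then the curve lies in the Prym locus.
\end{prop}

\begin{proof}
We have $m_2=-m_1$, so $\delta_1^2=\delta_2^2$ and $\gamma_1=\gamma_2$. Hence $\rho_1=\rho_2$ and $b_3=0$. The involution $\iota(z)=-z$ exchanges the first two nodes, exchanges the branches of the third, and negates $\eta_c$. Both $f$ and $F$ vanish at $z_3^\pm=\pm\sqrt{3a}$, so $f$ is a multiple of $F$. Thus $f$ is odd and $\iota$ preserves $\eta_b$.

Choose the coordinates $s_i,s_i'$ so that $\iota$ permutes them. When $t_1=t_2$, the map $\iota$ extends to an involution of $X_t$ that negates $\eta_c(t)$ and preserves $\eta_b(t)$. Its fixed points are $0$, $P$ and two points of the third cylinder, so these surfaces lie in the Prym locus.

An invariant form vanishes at a fixed point, so $A$ vanishes on the plane $t_1=t_2$. Since $A_1\neq0$ by \eqref{E:ABodd}, this plane is the whole zero set of $A$ near the origin. It therefore contains the curve \eqref{E:curve}.
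\end{proof}

\begin{lem}\label{L:iso}
If some cylinder is isolated, then the curve lies in the Prym locus.
\end{lem}

\begin{proof}
Suppose it is the third. From $A_3=0$ we get $m_3=0$, and then $B_3=0$ gives $\sigma=0$. Since $m_2=-m_1\neq0$, this says $\delta_1^2/\mu_1=\delta_2^2/\mu_2$. But $\delta_1^2=\delta_2^2$, so $\mu_1=\mu_2$ and Proposition \ref{P:Prym} applies.
\end{proof}

\section{Cases that do not occur}\label{S:imp}

This section shows that Proposition \ref{P:Prym} also applies when $\beta\neq0$ and $\mu=(1,1,n)$.

\begin{lem}\label{L:key}
Suppose $n\geq2$ and $m_3\neq0$. Then $p\neq0,\pm3$ and $b_3\neq0$, and
\begin{equation}\label{E:key}
2pq=np^2-9n-6.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{E:bracket}, $\gamma$ is proportional to $(p-1,-p-1,2)$. For this computation rescale $z$ so that $m=(p+3,\,p-3,\,-2p)$; this changes $\delta_i$ and $\gamma_i$ by a common factor. We have $p\neq0$ by hypothesis. By \eqref{E:linear} and \eqref{E:ABodd}, if one of $m_1,m_2$ vanished then so would the other. So $p\neq\pm3$.

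Write $\delta_i^2=9W_i$ and $w=W_3$. By \eqref{E:delta},
$$W_1=w+p^2-2p-3,\qquad W_2=w+p^2+2p-3.$$
The weights $\mu_id_i^2$ are proportional to $(W_1,W_2,w/n)$, and $\eps_2=-3(p^2+3)$. Hence
\begin{align*}
\sigma&=4p\,\frac{w+p^2-9-w/n}{2w+2p^2-6+w/n},\\
H_1/9&=4(p+3)(w-2p-6)+\sigma(w-8p-12),\\
H_2/9&=4(p-3)(w+2p-6)+\sigma(w+8p-12).
\end{align*}
The equation $A_1B_2=A_2B_1$ reads $(p-3)(p-1)H_1+(p+3)(p+1)H_2=0$, that is,
$$4p(p^2-9)(w-4)+\sigma\big((p^2+3)w+20p^2-36\big)=0.$$
Substituting for $\sigma$, clearing the denominator and dividing by $12p$, we get
\begin{equation}\label{E:poly}
(p^2-9)\,w(w+p^2-5)+4W_1W_2-\frac{4w}{n}(w+2p^2-6)=0.
\end{equation}

On the other hand, $\rho$ is proportional to $\big(\frac{p-1}{W_1},-\frac{p+1}{W_2},\frac{2n}{w}\big)$. So up to a common nonzero factor,
$$\rho_1-\rho_2=pw(w+p^2-5),\qquad \rho_1+\rho_2-2\rho_3=-w(w-p^2-3)-2nW_1W_2.$$
With these values, $pn$ times the left side of \eqref{E:poly} equals
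$$(np^2-9n-6)(\rho_1-\rho_2)-2p(\rho_1+\rho_2-2\rho_3).$$
This expression therefore vanishes. As $p\neq0$ and the $\rho_i$ are not all equal, we have $\rho_1\neq\rho_2$. So $b_3\neq0$, and \eqref{E:qr} gives \eqref{E:key}.
\end{proof}

\begin{lem}\label{L:n2}
If $n\geq2$, then $m_3=0$.
\end{lem}

\begin{proof}
Suppose not, so that Lemma \ref{L:key} applies.

\emph{Case (C).} By \eqref{E:key} and its conjugates, the map $h(x)=(nx^2-9n-6)/2x$ permutes $p,q,r$ cyclically. By Lemma \ref{L:pqr}, one of these numbers, call it $x$, has $|x|<1$. Then $|h(x)|>4n+3\geq11$. For $|y|\geq9$ we have $|h(y)|\geq|y|-12/|y|$. Thus $|h(h(x))|>9$ and $|h(h(h(x)))|>7$, which contradicts $h(h(h(x)))=x$.

\emph{Case (Q1).} Comparing \eqref{E:key} with its conjugate gives $q=r$. By Lemma \ref{L:pqr} we may assume $q=1$ and $p<-1$. Then \eqref{E:key} becomes $(p+3)(np-3n-2)=0$. This forces $p=-3$, which was excluded.

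\emph{Case (Q2).} Comparing \eqref{E:key} with its conjugate gives $p^2=q^2$. Hence $q=-p$ and $(n+2)p^2=9n+6$. So $p^2$ is rational, while $p$ differs from its conjugate and is irrational. Since $d$ is rational, so is
$$\frac{W_1+W_2-2W_3}{W_2-W_1}=\frac{p^2-3}{2p}.$$
Therefore $p^2=3$, which gives $n=0$, a contradiction.
\end{proof}

\begin{lem}\label{L:n1}
If $n=1$, then some $m_i$ vanishes.
\end{lem}

\begin{proof}
Suppose not. Since the $m_i$ are distinct and sum to zero, their squares are distinct. So the $d_i^2=\delta_i^2$ are distinct, and by \eqref{E:Z} they are a nonconstant affine function of the $\gamma_i^2=c_i^2d_i^2$. In particular
\begin{equation}\label{E:mob}
U_i=x_1+y_1/V_i
\end{equation}
for some real constants $x_1,y_1$.

\emph{Case (Q1).} Scale so that $c$ and $d$ are conjugate, making $\gamma$ rational. By conjugation, $c_i^2$ is also a nonconstant affine function of $\gamma_i^2$. Then $c_i^2d_i^2=\gamma_i^2$ is an equation of degree exactly two satisfied by the three distinct numbers $\gamma_i^2$. This is impossible.

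\emph{Case (Q2).} By conjugation, $T_i$ is also an affine function of $1/V_i$. Then \eqref{E:UVT} gives a monic quadratic equation satisfied by the three distinct numbers $V_i$. This is again impossible.

\emph{Case (C).} Each of $U,V,T$ has distinct entries, and the conjugates of \eqref{E:mob} are
$$V_i=x_2+y_2/T_i,\qquad T_i=x_3+y_3/U_i,$$
with real coefficients and $y_1y_2y_3\neq0$. If $y_1,y_2,y_3$ were all negative, the entries of $U$, $V$ and $T$ would be ordered in the same way, contradicting \eqref{E:UVT}. By cyclic symmetry we may assume $y_1>0$. Consider the interval on which $v$ and $y_2/(v-x_2)$ are both positive. It contains the $V_i$, and on it the function
$$v\mapsto v+x_1+\frac{y_1}{v}+\frac{y_2}{v-x_2}$$
is strictly convex. By \eqref{E:UVT} it takes the value $1$ at all three $V_i$, a contradiction.
\end{proof}

Together with Corollary \ref{C:moduli} and Section \ref{S:Prym}, these lemmas prove

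\begin{prop}\label{P:odd}
If $\beta\neq0$, the curve lies in the Prym locus.
\end{prop}

\section{The hyperelliptic component}\label{S:hyp}

In this section we assume $\beta=0$, and show that only three cusps are possible.

Put $\zeta_i=\delta_i^2$. These are distinct positive numbers, and \eqref{E:moments} gives
\begin{equation}\label{E:Zh}
\sum\gamma_i\zeta_i=\sum c_i\delta_i^3=0.
\end{equation}
Case (Q2) cannot occur. Indeed, the conjugate of \eqref{E:Zh} would be $\sum b_i\delta_i^3=0$, which would make $(\delta_i^3)$ proportional to $(\delta_i)$.

Now $f$ is an affine function of $z^2$, and $g$ is an affine function of $z^4+\sigma z^2$, where in this section
$$\sigma=-\sum\mu_id_i^2(\zeta_j+\zeta_k)\Big/\sum\mu_id_i^2.$$
Up to nonzero factors independent of $i$, Proposition \ref{P:AB} gives
\begin{equation}\label{E:ABh}
A_i=\lambda_i\gamma_i,\qquad B_i=\lambda_i\mu_i\gamma_i^2(2\zeta_i+\sigma).
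\end{equation}
Since $A_i\neq0$, no cylinder is isolated, so $\mu=(1,1,n)$. By \eqref{E:bracket} and \eqref{E:Zh}, there is a $u$ such that $\zeta$ is proportional to $(u+1,\,u-1,\,u-p)$. Put $v=(u-p)/n$.

\begin{lem}\label{L:cheb}
If $A_1B_2=A_2B_1$, then $b_3\neq0$ and
$$v=(p^2-2)u+p,\qquad 2r=3p-p^3.$$
This cannot happen in case (C).
\end{lem}

\begin{proof}
Rescale $z$ so that $\zeta=(u+1,u-1,u-p)$. The weights $\mu_id_i^2$ are proportional to $(u+1,u-1,v)$, so
$$\sigma=-2(2u^2-1-pu+uv)/(2u+v).$$
By \eqref{E:ABh}, the hypothesis reads $2(pu-1)+p\sigma=0$. This simplifies to the formula for $v$.

The vector $(\rho_i^{-1})$ is proportional to $\big(\frac{u+1}{p-1},-\frac{u-1}{p+1},\frac v2\big)$. So up to a common nonzero factor,
\begin{align*}
\rho_1^{-1}-\rho_2^{-1}&=2(pu+1),\\
\rho_1^{-1}+\rho_2^{-1}-2\rho_3^{-1}&=2(u+p)-(p^2-1)v=(3p-p^3)(pu+1).
\end{align*}
These cannot both vanish, so $b_3\neq0$, and \eqref{E:qr} gives the formula for $r$.

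In case (C), the map $x\mapsto(3x-x^3)/2$ would permute $p,q,r$ cyclically. As this map preserves $[-1,1]$, that contradicts Lemma \ref{L:pqr}.
\end{proof}

Call the triple $(\mu,\gamma,\zeta)$ the \emph{data} of the cusp, where $\gamma$ and $\zeta$ are taken up to scale and the cylinders up to relabeling. The data determine the nodal curve and the vectors $c,b,d$, and hence the family $X_t$ and the functions $A$ and $B$.

\begin{lem}\label{L:h1}
If $n\geq2$, then $K$ is quadratic, and the data are $\mu=(1,1,2)$, $\gamma=(-3,1,2)$, $\zeta=(3,1,4)$.
\end{lem}

\begin{proof}
By Corollary \ref{C:moduli} and Lemma \ref{L:cheb} we are in case (Q1), and conjugating $2r=3p-p^3$ gives $q=r$. By Lemma \ref{L:pqr} we may assume $r=1$ and $p<-1$. Then $(p-1)^2(p+2)=0$, so $p=-2$ and $\gamma=(-3,1,2)$ up to scale. Solving $(u+2)/n=2u-2$ shows that $\zeta$ is proportional to $(4n+1,3,6n)$.

The conjugate of \eqref{E:Zh} is $\sum\mu_i^2\gamma_i^3/\zeta_i=0$. This says $-\frac{27}{4n+1}+\frac{4n+1}{3}=0$, so $n=2$.
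\end{proof}

\begin{lem}\label{L:h2}
If $n=1$ and $K$ is quadratic, then the data are $\gamma=(1,1,-2)$, $\zeta=(2-\sqrt3,\,2+\sqrt3,\,2)$.
\end{lem}

\begin{proof}
By \eqref{E:Zh} and its conjugate, $\gamma$ is orthogonal to $(1,1,1)$, $V$ and $U$. So $U_i$ is an affine function of $V_i$, and $\gamma_i$ is proportional to $V_j-V_k$. Since $\sum V_i=1$, we find that $U_iV_i$ is proportional to
$$(V_j-V_k)^2=-3V_i^2+2V_i+\text{const}.$$
Two quadratic polynomials that agree at three points are equal, so $U_i$ is proportional to $2-3V_i$. Summing over $i$ gives $U_i=\frac23-V_i$, and hence $T_i=\frac13$. After reorienting core curves and rescaling,
$$b=(1,1,1),\qquad c_i=\cos\theta_i,\qquad d_i=\sin\theta_i,\qquad \theta_i=\theta+\tfrac{2\pi}3 i.$$
Here $\theta$ is not a multiple of $\pi/6$, because $c_id_i\neq0$.

To find $\theta$ we use the cross-ratio equation of \cite{BM}, which we rederive. Let $Y$ be the imaginary part of the period matrix, normalized along the $\alpha_i$. On the \Tm\ curve the forms $\eta_c,\eta_b,\eta_d$ are orthogonal for the Hodge inner product. So $Y$ is a linear combination of $cc^T$, $bb^T$ and $dd^T$, and \eqref{E:orth} gives $\sum c_ib_id_iY_{jk}=0$. At the cusp, $Y_{jk}$ tends to a fixed nonzero multiple of
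$$\log\left|\frac{\delta_j-\delta_k}{\delta_j+\delta_k}\right|=\log\big|\sqrt3\cot\theta_i\big|.$$
Since $\sum\sin2\theta_i=0$, we conclude that
$$\Phi(\theta):=\sum_i\sin2\theta_i\,\log|\cot\theta_i|=0.$$

The function $\Phi$ is continuous and odd, with period $\pi/6$, so it vanishes at $0$ and $\pi/12$. Between these points,
$$\Phi''+4\Phi=-4\sum\cot2\theta_i=-12\cot6\theta<0.$$
Thus $\Phi/\cos2\theta$ is a strictly concave function of $\tan2\theta$ there, and so is positive. It follows that $\theta$ is an odd multiple of $\pi/12$. Every such value gives the stated data.
\end{proof}

\begin{lem}\label{L:h3}
If $K$ is cubic, then $n=1$ and there is at most one possibility for the data.
\end{lem}

\begin{proof}
We have $n=1$ by Lemma \ref{L:h1}. The numbers $p,q,r$ are distinct conjugates, by Lemma \ref{L:pqr}. Let $\eps_1,\eps_2,\eps_3\in\bQ$ now denote their elementary symmetric functions.

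Since $d_i^2=(c_id_i)(d_ib_i)/(b_ic_i)$, formula \eqref{E:bracket} expresses $\gamma$ and $\zeta$ in terms of $p,q,r$. Equation \eqref{E:Zh} becomes
$$\frac{(p-1)^2(q-1)}{r-1}+\frac{(p+1)^2(q+1)}{r+1}+4=0,$$
or $(p^2+1)(qr-1)+2p(r-q)+2(r^2-1)=0$. Using $r^2=(\eps_1-p)r-qr$ and $qr=\eps_2-p(\eps_1-p)$, we rewrite this as
\begin{equation}\label{E:mobh}
2pr+2\eps_1r+(\eps_3-\eps_1)p=\eps_2+3.
\end{equation}
Add \eqref{E:mobh} to its two conjugates, and then do the same after multiplying it by $q$. This gives
$$\eps_2=\eps_1(\eps_1+\eps_3)-9,\qquad \eps_3(\eps_2+6)=3\eps_1,$$
and therefore $(\eps_1+\eps_3)(\eps_1\eps_3-3)=0$.

By \eqref{E:mobh}, the M\"obius map with matrix $\left(\begin{smallmatrix}\eps_1-\eps_3&\eps_2+3\\2&2\eps_1\end{smallmatrix}\right)$ permutes $p,q,r$ cyclically, so it has order three. Hence its determinant, which is $12-4\eps_1\eps_3$, is nonzero and equals the square of its trace $3\eps_1-\eps_3$. We conclude that $\eps_3=-\eps_1$, $\eps_1=\pm1$ and $\eps_2=-9$.

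So $\pm p$ is a root of $x^3-x^2-9x+1$, and the sign and the root determine $q$ and $r$. There are thus at most six labeled solutions. Since $\gamma$ is not proportional to a rational vector, the $|\gamma_i|$ are distinct. So the six relabelings of one solution are all different, and they exhaust the list.
\end{proof}

\begin{lem}\label{L:unique}
In each of Lemmas \ref{L:h1}, \ref{L:h2} and \ref{L:h3}, at most one \Tm\ curve has a cusp with the given data.
\end{lem}

\begin{proof}
It suffices to show that the data determine the curve \eqref{E:curve}, up to rescaling $\tau$.

If $n=2$, the coefficient of $\tau$ in $A$ determines $\kappa_2/\kappa_1$. The coefficient of $\tau^2$ is $\kappa_3A_3$ plus a quadratic form in $\kappa_1,\kappa_2$, so it determines $\kappa_3/\kappa_1^2$.

If $n=1$, then $A_1B_2\neq A_2B_1$. This follows from Lemma \ref{L:cheb} in the cubic case. In the quadratic case it follows from \eqref{E:ABh}, since $\gamma_1=\gamma_2$ and $\zeta_1\neq\zeta_2$. So the two equations \eqref{E:linear} are independent, and they determine $(\kappa_1:\kappa_2:\kappa_3)$.
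\end{proof}

\begin{proof}[Proof of Theorems \ref{T:odd} and \ref{T:hyp} and Corollary \ref{C:list}]
The Prym locus lies in $\odd$, and $\beta=0$ implies that the curve lies in $\hyp$. So by Proposition \ref{P:odd}, every non-arithmetic \Tm\ curve in $\odd$ lies in the Prym locus, and every one in $\hyp$ has $\beta=0$ in each direction with three cylinders.

The double regular heptagon and the regular $12$-gon are Veech surfaces in $\hyp$, with trace fields $\bQ(\cos\frac{\pi}{7})$ and $\bQ(\sqrt3)$ \cite{V,V2}. By Lemmas \ref{L:h3} and \ref{L:unique}, the first generates the only curve in $\hyp$ with cubic trace field. The $12$-gon has three cylinders parallel to a side, with moduli proportional to $(1,1,2)$, and three cylinders parallel to a longest diagonal, with equal moduli. It therefore realizes the data of both Lemma \ref{L:h1} and Lemma \ref{L:h2}. By Lemma \ref{L:unique} it generates the only curve in $\hyp$ with quadratic trace field. This proves Theorem \ref{T:hyp}.

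Every orbit closure is an affine invariant submanifold \cite{EM,EMM}. In $\cH(4)$, those of rank one are closed orbits, and the only proper one of higher rank is the Prym locus \cite{NW,ANW}. This proves Theorem \ref{T:odd}.

Finally, consider a non-arithmetic curve in the Prym locus. The anti-invariant cohomology is rational of dimension four and contains $\bV_0$, so $K$ is quadratic and this space is the sum of $\bV_0$ and its conjugate. By Theorem \ref{T:Mo}, the Prym variety has real multiplication by $K$ with eigenform $\omega$. So the curve is one of those in \cite{McPrym}, and Corollary \ref{C:list} follows.
\end{proof}

\end{document}
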